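\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[subsection]{Remark}

\newcommand{\ra}{\longrightarrow}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Aut}{\mathrm{Aut}}
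\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Spf}{\mathrm{Spf}\,}

\begin{document}

\title{On the rigidity of Shimura varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of Mostow--Margulis rigidity in characteristic $p>2$. Consider the reductions, at a hyperspecial prime, of two simple Shimura varieties of Hodge type or of finite \'etale covers of their integral models. If the first has real rank at least $2$, then every separable dominant morphism from it to the second is \'etale and lifts to the Witt ring. As an application, such a variety acquires no new automorphisms in characteristic $p$ and, if it is proper, no new \'etale correspondences.
\end{abstract}

\maketitle

\section{Introduction}

By the rigidity theorems of Mostow, Margulis and Mok (see \cite{Mar}, \cite{Mok}), a dominant morphism from an irreducible complex locally symmetric variety of rank at least $2$ to another one is a covering, and it comes from an isomorphism of algebraic groups. We ask whether further morphisms appear after reduction modulo $p$. The Frobenius is one, so we consider separable morphisms only. In dimension one they do appear: the Klein quartic is a Shimura curve with $168$ automorphisms, and its reduction modulo $3$ has $6048$ (see \cite{Elk}). For two fixed proper varieties, spreading out excludes this for large $p$. That argument says nothing about a given prime, and nothing about correspondences, which involve covers of unbounded degree. We settle the question in rank at least $2$, for every odd hyperspecial prime and all covers at once.

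The closest earlier work that we know concerns curves. Bogomolov and Tschinkel \cite{BoT} and Krishnamoorthy \cite{Kr1} study \'etale correspondences of curves in characteristic $p$. In \cite{Kr2}, Krishnamoorthy lifts a correspondence which preserves a suitable rank $2$ local system. He passes to a crystalline companion, chooses a versal Barsotti--Tate group in it, and applies the lifting theorem of Xia \cite{Xia}. Our proof has the same outline. The main new point is \ref{unique lattice}: an $F$-isocrystal of semisimple Lie algebras has essentially at most one lattice with generically surjective Kodaira--Spencer map. We prove this with the metric of the Bruhat--Tits building, which has been applied to $F$-isocrystals over a point by Rapoport and Zink \cite{RZ} and by Cornut and Nicole \cite{CN}.

\subsection{Main results}
Throughout, $p$ is an odd prime, $k=\overline{\F}_p$ and $W=W(k)$. We fix an embedding $W\subset\C$. Take a Shimura datum of Hodge type with group $G$, such that $G^{\ad}$ is $\Q$-simple. Take a level which is hyperspecial at $p$ and neat, and for which the universal abelian scheme has a full level structure of some level $\geq 3$. Let $\cS$ be a connected component of the base change to $W$ of the integral canonical model \cite{Kis1}.

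By a \emph{Shimura scheme} we mean a connected finite \'etale cover $\cX$ of such an $\cS$. It need not be a congruence cover. Its \emph{rank} is the real rank of $G^{\ad}$, and its special fiber is denoted by $X$. If $\cS$ is proper, then every connected finite \'etale cover of $\cS_k$ is the special fiber of a Shimura scheme.

\begin{thm}\label{main}
Let $\cX_1$ and $\cX_2$ be Shimura schemes, and assume that $\cX_1$ has rank at least $2$. Then every separable dominant $k$-morphism $f:X_1\ra X_2$ is \'etale and lifts to an \'etale $W$-morphism $\tilde f$,
\[\xymatrix{
X_1\ar[r]^{f}\ar[d] & X_2\ar[d]\\
\cX_1\ar[r]^{\tilde f} & \cX_2 .
}\]
Moreover $\tilde f_\C$ is a finite covering, so it is induced by an isomorphism of the symmetric domains.
\end{thm}

The rank is used only to compare the adjoint $\ell$-adic local systems $\V_1$ and $\V_2$, which are defined in \ref{notation}. The rest of the proof gives a criterion which also applies in rank one.

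\begin{thm}\label{criterion}
Assume that $X_1$ is proper or has dimension at least $2$. Let $f:X_1\ra X_2$ be separable and dominant. If $f^*\V_2\cong\V_1$ as local systems of Lie algebras on $X_1$, then the conclusions of \ref{main} hold.
\end{thm}

\begin{rmk}
Theorem \ref{main} is false for curves. We do not know whether it holds for ball quotients of dimension at least $2$, where we prove only \ref{criterion}. We do not treat $p=2$.
\end{rmk}

As an application, we show in \ref{isom} that $\Aut(X)=\Aut(\cX/W)$ in rank at least $2$. If $X$ is also proper, then all its \'etale correspondences lift, and so does every variety which shares a finite \'etale cover with it (see \ref{corr}).

\subsection{Structure of the paper}
Section \ref{example} gives an example in dimension one. The proofs of \ref{main} and \ref{criterion} occupy Sections \ref{comparison} and \ref{lifting}, and have four steps:
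\begin{enumerate}[I]
\item Isocrystals: $f$ preserves the adjoint local system, and hence the adjoint $F$-isocrystal.
\item Crystals: a separable $f$ also preserves the lattice and the Hodge filtration.
\item Formal lifting: exactly one formal lifting of $f$ respects the Hodge filtration.
\item Algebraization: this formal lifting is algebraic.
\end{enumerate}
Section \ref{application} contains the applications. Appendix \ref{appendix} proves a Koecher principle, which is needed only when $X_1$ is not proper.

\subsection{Notation}\label{notation}
For a Shimura scheme $\cX$, let $\hat\cX$ be the $p$-adic completion, and write $\cX(\C)=\Gamma\backslash D$. Here $D$ is a bounded symmetric domain and $\Gamma\subset G^{\ad}(\Q)$ is a torsion free, Zariski dense arithmetic group. Fix a prime $\ell\neq p$. The tower of level structures at $\ell$ gives
\[\rho:\pi_1(\cX)\ra G^{\ad}(\Q_\ell),\]
whose restriction to $\Gamma$ is conjugate to the inclusion. Let $\V$ be the local system of Lie algebras obtained from $\rho$ by the adjoint representation. The hyperspecial subgroup determines a semisimple $\Z_p$-model of $G^{\ad}$, and we write $\fg$ for its Lie algebra. Objects attached to $\cX_i$ carry the index $i$.

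We will often use the following fact. An automorphism $u$ of a semisimple Lie algebra in characteristic $0$ which commutes with a Zariski dense group of inner automorphisms is the identity. Indeed, $\ad(uv)=u\,\ad(v)\,u^{-1}=\ad(v)$ for all $v$.

\section{An example in dimension one}\label{example}

A component of the modular curve of full level $4$ over $W$ is $\cS=\PP^1_W-(\{0,\infty\}\cup\mu_4)$. Let $q\geq 9$ be a power of $p$ with $q\equiv 1 \pmod 4$. The map $x\mapsto x^{(q-1)/4}$ makes
\[\cX=\PP^1_W-(\{0,\infty\}\cup\mu_{q-1})\]
a finite \'etale cover of $\cS$. So $\cX$ is a Shimura scheme of rank $1$.

Its special fiber is $\PP^1_k-\PP^1(\F_q)$, on which $x\mapsto x+1$ acts. On the other hand, $\Aut(\cX_\C)$ is a finite subgroup of $\mathrm{PGL}_2(\C)$ containing a rotation of order $q-1\geq 8$. It is therefore cyclic or dihedral, and it preserves $\{0,\infty\}$. Hence $x\mapsto x+1$ does not lift.

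\section{Comparison of the crystals}\label{comparison}

\subsection{Step I}
We begin with the known results that we need.

By \cite{MP}, $\cS$ is the complement of a relative normal crossings divisor in a smooth proper $W$-scheme. So restriction to the special fiber is an equivalence between the finite \'etale covers of $\cS$ and the tame covers of $\cS_k$ (\cite[XIII, \S 2]{SGA1}, \cite[Appendix A]{LO}). In particular, the special fiber of a Shimura scheme is nonempty and connected. Every connected finite \'etale cover of $\cX$ has a $W$-point, hence a geometrically connected generic fiber. Thus $\Gamma$ has dense image in $\pi_1(\cX)$.

\begin{thm}[{\cite[Chapter VIII]{Mar}}]\label{margulis}
Let $\Gamma\subset H(\Q)$ be an arithmetic subgroup of a $\Q$-simple adjoint group of real rank at least $2$. Let $H'$ be a connected adjoint semisimple group over a field $K$ of characteristic $0$. Then any homomorphism $\Gamma\ra H'(K)$ with Zariski dense image extends to a $K$-homomorphism $H_K\ra H'$.
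\end{thm}

The crystalline cohomology of the universal abelian scheme, with its Tate tensors, defines a torsor under the reductive model of $G$. Pushing it out along the adjoint representation gives a locally free crystal of Lie algebras $\Lambda$ on $X/W$. There is a Frobenius $\varphi$ on $\Lambda[1/p]$ which respects the bracket. We also write $(\Lambda,\nabla)$ for the corresponding bundle with connection on $\hat\cX$.

\begin{prop}[{\cite[\S\S 1.5, 2.3]{Kis1}, \cite{Lov}, \cite[Corollary 2.3.1]{Kis2}}]\label{crystal}
\
\begin{enumerate}
\item On $\hat\cX$ there is a Hodge filtration $\Fil^1\subset\Fil^0\subset\Fil^{-1}=\Lambda$. \'Etale locally it is the filtration of $\fg\otimes\mathcal O$ by the weights of a minuscule cocharacter $\mu$. It satisfies Griffiths transversality.
\item The Kodaira--Spencer map is an isomorphism
\[\ks:T_{\hat\cX/W}\ra\gr^{-1}\Lambda=\Lambda/\Fil^0 .\]
The Higgs field on $\gr\,\Lambda$ in the direction $\delta$ is $\ad(\ks(\delta))$.
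\item Let $\kappa$ be algebraically closed, and let $M$ be the value of $\Lambda$ on $W(\kappa)$ at a point of $X(\kappa)$. Then $\Fil^j(M/pM)$ is the image of $M\cap p^j\varphi^{-1}(M)$.
\item Descend $X\ra\cS_k$ to a finite field. At a closed point $x$, the $\ell$-adic Frobenius elements for all $\ell\neq p$ and the linearized crystalline Frobenius are geometrically conjugate to one element $\gamma_x\in G(\Q)$.
\end{enumerate}
\end{prop}

The $F$-isocrystal $\Lambda[1/p]$ is a direct summand of the endomorphisms of the $F$-isocrystal of an abelian scheme. So it is overconvergent, together with its bracket, by \cite{Et} and \cite{Ked}.

\begin{thm}\label{companions}
Let $Y$ be a smooth geometrically connected variety over a finite field.
\begin{enumerate}
\item \textup{(\cite[Proposition A.4.1]{Abe})} Two semisimple overconvergent $\overline\Q_p$-$F$-isocrystals on $Y$ with the same characteristic polynomials of Frobenius at all closed points are isomorphic.
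\item \textup{(\cite{DA})} In a compatible system of semisimple lisse sheaves and overconvergent $F$-isocrystals on $Y$, the identity components of the arithmetic monodromy groups have the same root datum. In particular they have the same dimension.
\end{enumerate}
\end{thm}

Now we compare the two local systems.

\begin{prop}\label{ladic}
If $\cX_1$ has rank at least $2$ and $f:X_1\ra X_2$ is dominant, then $f^*\V_2\cong\V_1$ as local systems of Lie algebras.
\end{prop}

\begin{proof}
Let $\rho'=\rho_2\circ f_*:\pi_1(X_1)\ra G_2^{\ad}(\Q_\ell)$. The abelian scheme pulled back from $X_2$ has a full level structure of level $\geq 3$, so it is semistable at every discrete valuation of $k(X_1)$. Hence the covers of $X_1$ defined by $\rho'$ are tame over $\cS_{1,k}$, and $\rho'$ factors through $\pi_1(\cX_1)$. Since $f$ is dominant, $f_*$ has open image. So $\rho'(\Gamma_1)$ is Zariski dense. By \ref{margulis} and the density of $\Gamma_1$, there is a surjection
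\[a:G_{1,\Q_\ell}^{\ad}\ra G_{2,\Q_\ell}^{\ad}\qquad\text{with}\qquad \rho'=a\circ\rho_1 .\]

Descend $f$ and the covers $X_i\ra\cS_{i,k}$ to a finite field $\F_q$. For $\gamma$ in the arithmetic fundamental group, $\rho'(\gamma)^{-1}a(\rho_1(\gamma))$ centralizes the image of the geometric one, so it is trivial. Thus $\rho'=a\circ\rho_1$ holds over $\F_q$.

It remains to show that $a$ is injective. Write $G_1^{\ad}=\mathrm{Res}_{E/\Q}G'$ with $G'$ absolutely simple. Then
\[\V_1\otimes\overline\Q_\ell=\bigoplus_{\tau:E\ra\overline\Q_\ell}\V_\tau,\qquad
f^*\V_2\otimes\overline\Q_\ell\cong\bigoplus_{\tau\in J}\V_\tau\]
for a nonempty set $J$. The $\V_\tau$ are irreducible and pairwise nonisomorphic. By \ref{crystal}(4), the Frobenius at $x$ has trace $\tau(t_x)$ on $\V_\tau$, where $t_x\in E$ is the trace of $\gamma_x$ on $\Lie G'$. By the same result for $X_2$, the sum $\sum_{\tau\in J}\tau(t_x)$ is rational. So for any $s\in\mathrm{Gal}(\overline\Q/\Q)$, the sums over $J$ and over $sJ$ have the same Frobenius traces. The Chebotarev theorem gives $sJ=J$. Hence $J$ contains every $\tau$.
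\end{proof}

So \ref{main} follows from \ref{criterion}. From now until the end of Section \ref{lifting}, we assume that $f$ is as in \ref{criterion}.

\begin{prop}\label{iso}
There is an isomorphism of $F$-isocrystals of Lie algebras
\[\iota:\Lambda_1[1/p]\ra f^*\Lambda_2[1/p],\]
and only one which is defined over a finite field.
\end{prop}

\begin{proof}
Descend to any sufficiently large $\F_q$. The isomorphism $f^*\V_2\cong\V_1$ is unique by \ref{notation}, so it is defined over $\F_q$. Let $\mathcal V_1$ and $\mathcal V_2$ be $\Lambda_1[1/p]$ and $f^*\Lambda_2[1/p]$ with their $q$-Frobenius, and with scalars extended from $W(\F_q)[1/p]$ to $\overline\Q_p$. By \ref{crystal}(4), both are compatible with $\V_1$.

Let $V_i$ be a fiber of $\mathcal V_i$ and let $B_i$ be the monodromy group. It preserves the bracket, so $B_i\subset\Aut(V_i)$ and $\dim B_i\leq\dim V_i$. The monodromy group of the semisimplification is a reductive quotient of $B_i$, and it has dimension $\dim V_i$ by \ref{companions}(2). Therefore $B_i^\circ=\Aut(V_i)^\circ$, and $\mathcal V_i$ is semisimple.

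By \ref{companions}(1), $\mathcal V_1\cong\mathcal V_2$. This identifies $B_1$ and $B_2$ with one group $B$. The maps $\ad:V_i\ra\Lie B$ are $B$-equivariant isomorphisms of Lie algebras. Hence there is an isomorphism $\iota:\mathcal V_1\ra\mathcal V_2$ which respects the brackets, and it is unique by \ref{notation}. By uniqueness, $\iota$ is Galois invariant, so it is defined over $W(\F_q)[1/p]$. The map $\varphi\circ\mathrm{Frob}^*(\iota)\circ\varphi^{-1}$ is another such isomorphism, so $\iota$ commutes with $\varphi$.
\end{proof}

\subsection{Step II}
Split $\fg=\fg^+\oplus\fg^0$, where $\fg^+$ corresponds to the $\Q_p$-simple factors of $G^{\ad}$ on which $\mu$ is nontrivial. This gives $\Lambda=\Lambda^+\oplus\Lambda^0$, and $\gr^{-1}\Lambda=\gr^{-1}\Lambda^+$. In this step we prove the following.

\begin{thm}\label{unique lattice}
The map $\iota$ restricts to an isomorphism of crystals $\Lambda_1^+\ra f^*\Lambda_2^+$, which respects the Hodge filtrations modulo $p$.
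\end{thm}

We first work over a point. Let $\kappa$ be an algebraically closed field of characteristic $p$, and let $V$ be a split semisimple Lie algebra over $W(\kappa)[1/p]$. Call a lattice $M\subset V$ \emph{hyperspecial} if it is the Lie algebra of a semisimple $W(\kappa)$-model of the adjoint group $\Aut(V)^\circ$. These lattices are the hyperspecial vertices of the Bruhat--Tits building.

If $M'$ is a second one, then $M'=\nu(p)^{-1}M$ for a cocharacter $\nu$ of the model attached to $M$. It defines a filtration
\[\Fil^j_{M'}=\text{image of }M\cap p^jM'\text{ in }M/pM,\]
which is the sum of the weight spaces of $\nu$ of weight $\geq j$. Any two parabolic subgroups contain a common maximal torus. So the filtrations defined by two hyperspecial lattices $M'$ and $M''$ are split by cocharacters $\nu'$ and $\nu''$ of one maximal torus of the special fiber. Put
\[(M',M'')_M=\sum_\alpha\langle\alpha,\nu'\rangle\langle\alpha,\nu''\rangle,\]
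where $\alpha$ runs over the roots.

We metrize the building by this quadratic form. Then $d(M,M')^2=(M',M')_M$, and $(M',M'')_M$ equals $d(M,M')\,d(M,M'')$ times the cosine of the angle at $M$. The building is a CAT(0) space (\cite[II.10A]{BH}), so the law of cosines (\cite[II.1.9]{BH}) gives
\begin{equation}\label{cosine}
d(M',M'')^2\ \geq\ d(M,M')^2+d(M,M'')^2-2(M',M'')_M .
\end{equation}

\begin{lemma}\label{quadrilateral}
Let $\varphi$ be a Frobenius semilinear automorphism of the Lie algebra $V$. For any hyperspecial lattices $M_1$ and $M_2$,
\[(M_2,\varphi^{-1}M_1)_{M_1}+(M_1,\varphi^{-1}M_2)_{M_2}\geq 0 .\]
\end{lemma}

\begin{proof}
Put $N_i=\varphi^{-1}M_i$, and let $c$ be the midpoint of $M_1$ and $N_2$. For any point $z$, the CN inequality (\cite[II.1.9]{BH}) says
\[2d(z,c)^2\leq d(z,M_1)^2+d(z,N_2)^2-\tfrac12 d(M_1,N_2)^2 .\]
Add the cases $z=M_2$ and $z=N_1$, and use $d(M_2,N_1)^2\leq 2d(M_2,c)^2+2d(N_1,c)^2$. Since $\varphi$ is an isometry, $d(N_1,N_2)=d(M_1,M_2)$, and we get
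\[d(M_2,N_1)^2+d(M_1,N_2)^2\leq 2d(M_1,M_2)^2+d(M_1,N_1)^2+d(M_2,N_2)^2 .\]
Now bound the two terms on the left from below by (\ref{cosine}), at $M_1$ and at $M_2$ respectively.
\end{proof}

We return to $f$. Let $\Spf R$ be a nonempty affine open of $\hat\cX_1$, and let $\kappa$ be an algebraic closure of $k(X_1)$. Lift $R\ra\kappa$ to a map $R\ra W(\kappa)$. It factors through the discrete valuation ring $R_{(p)}$, over which $W(\kappa)$ is flat. Through $\iota$, the values of $\Lambda_1$ and $f^*\Lambda_2$ on $W(\kappa)$ become two hyperspecial lattices $M_1$ and $M_2$ in one pair $(V,\varphi)$. By \ref{crystal}(3), the filtration of $M_i/pM_i$ defined by $\varphi^{-1}M_i$ is the Hodge filtration.

Write $V=\bigoplus V_\tau$ as the sum of its simple ideals. Since the groups are adjoint, $M_i=\bigoplus M_{i,\tau}$.

\begin{lemma}\label{obtuse}
Let $\{i,j\}=\{1,2\}$. Then $(M_j,\varphi^{-1}M_i)_{M_i}\leq 0$. If equality holds, then $M_{1,\tau}=M_{2,\tau}$ for every $\tau$ such that the Hodge filtration of $M_{i,\tau}/pM_{i,\tau}$ is nontrivial.
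\end{lemma}

\begin{proof}
Let $N=\Fil^0_{M_j}$ be the image of $M_1\cap M_2$ in $M_i/pM_i$. Both lattices come from $\nabla$-stable lattices over $R_{(p)}$, and so does their intersection. Hence $N$ comes from a horizontal subspace over $k(X_1)$. Its associated graded $\gr\,N$ for the Hodge filtration is then stable under the Higgs field.

The Kodaira--Spencer map of $\Lambda_1$ is $\ks_1$, and that of $f^*\Lambda_2$ is $f^*\ks_2\circ df$. Both are surjective at the generic point, the second because $f$ is separable. So by \ref{crystal}(2), $\gr\,N$ is stable under the bracket with all of $\gr^{-1}$.

Split the Hodge filtration and $\Fil_{M_j}$ by cocharacters $\mu$ and $\nu$ of one maximal torus $T$, and use $\mu$ to identify $M_i/pM_i$ with its associated graded. Then $\gr\,N=N$ is the sum of $\Lie T$ and the root spaces with $\langle\alpha,\nu\rangle\geq 0$. It contains $h=d\mu(1)$. For $e\in\gr^{-1}$ we have $[e,h]=e$, so $\gr^{-1}\subset N$. In other words,
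\[\langle\alpha,\mu\rangle=-1\ \Longrightarrow\ \langle\alpha,\nu\rangle\geq 0 .\]
Since $\mu$ is minuscule,
\[(M_j,\varphi^{-1}M_i)_{M_i}=-2\sum_{\langle\alpha,\mu\rangle=-1}\langle\alpha,\nu\rangle\leq 0 .\]
If equality holds, then $\nu$ kills every root with $\langle\alpha,\mu\rangle\neq 0$. An irreducible root system is not contained in the union of two hyperplanes. So $\nu$ is trivial on each simple factor on which $\mu$ is nontrivial.
\end{proof}

\begin{proof}[Proof of \ref{unique lattice}]
By \ref{quadrilateral}, equality holds in \ref{obtuse} for both values of $i$. Call $\tau$ \emph{active} if the Hodge filtration of $M_{i,\tau}/pM_{i,\tau}$ is nontrivial for at least one $i$. Then $M_{1,\tau}=M_{2,\tau}$ for every active $\tau$.

Write $\varphi(V_\tau)=V_{\tau+1}$. If $\tau$ is not active, then $M_{i,\tau}=\varphi^{-1}(M_{i,\tau+1})$ for $i=1,2$. So equality of the lattices at $\tau+1$ implies equality at $\tau$. Hence the lattices agree on every $\varphi$-orbit which contains an active index. By \ref{crystal}(3), the two Hodge filtrations then agree on such an orbit, and in particular both are nontrivial there. The $\varphi$-orbits correspond to the $\Q_p$-simple factors of either group. Therefore $M_1^+=M_2^+$, with the same Hodge filtration.

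Since $R/p\ra\kappa$ is injective, $R\subset W(\kappa)$ and $R[1/p]\cap W(\kappa)=R$. Take $\Spf R$ so small that all the bundles are free, and apply this to the matrix entries of $\iota$ and $\iota^{-1}$. We find that $\iota$ maps $\Lambda_1^+$ isomorphically onto $f^*\Lambda_2^+$. The two Hodge filtrations modulo $p$ consist of subbundles which agree at the generic point, so they agree everywhere.
\end{proof}

\begin{cor}\label{etale}
The morphism $f$ is \'etale.
\end{cor}

\begin{proof}
By \ref{unique lattice}, $\gr(\iota)$ matches the Higgs fields on $X_1$. The action of $\gr^{-1}$ by $\ad$ is faithful, because $[e,h]=e$. So $\gr^{-1}(\iota)\circ\ks_1=f^*\ks_2\circ df$, and $df$ is an isomorphism.
\end{proof}

\section{Lifting of the morphism}\label{lifting}

\subsection{Step III}
We correct a lifting of $f$ one power of $p$ at a time, using the Kodaira--Spencer isomorphism. For a height $2$ Barsotti--Tate group over a curve, this is the method of \cite{Xia}; see also \cite{Mo}.

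Let $U=\Spf R$ be an affine open of $\hat\cX_1$ which $f$ maps into an affine open of $X_2$ with \'etale coordinates. The Lie algebra $\Lambda_1^+(U)$ belongs to an adjoint semisimple $R$-group $H$. The adjoint representation of $H$ is a closed immersion. So $H$ is the closure in $\mathrm{GL}(\Lambda_1^+(U))$ of the group of inner automorphisms over $R[1/p]$, and it is determined by the Lie algebra. By \ref{crystal}(1), $\Fil^0$ is the Lie algebra of a parabolic subgroup $P\subset H$.

Let $g:U\ra\hat\cX_2$ be any lifting of $f$. The crystal property and \ref{unique lattice} give an isomorphism of Lie algebras $\Lambda_1^+(U)\cong g^*\Lambda_2^+$. So $g^*\Fil^0$ defines a second parabolic subgroup $P_g\subset H$, and $P_g\equiv P\pmod p$. We call $g$ \emph{adapted} if $P_g=P$.

\begin{prop}\label{formal}
There is a unique adapted lifting on each such $U$. These liftings glue to an \'etale morphism $\hat f:\hat\cX_1\ra\hat\cX_2$.
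\end{prop}

\begin{proof}
The scheme of parabolic subgroups of $H$ is smooth, with tangent space $\Lambda_1^+/\Fil^0$ at $P$. So for $m\geq 1$, the liftings modulo $p^{m+1}$ of $P_g$ modulo $p^m$ form a torsor under the sections of $\gr^{-1}\Lambda_1\cong f^*\gr^{-1}\Lambda_2$ over $U_k$. Likewise, the liftings modulo $p^{m+1}$ of $g$ modulo $p^m$ form a torsor under the sections of $f^*T_{X_2}$, and each of them extends to $U$.

Suppose that $g'\equiv g\pmod{p^m}$, with difference $\delta\in H^0(U_k,f^*T_{X_2})$ modulo $p^{m+1}$. In coordinates $t$, the canonical isomorphism $g'^*\Lambda_2^+\ra g^*\Lambda_2^+$ is
\[g'^*v\longmapsto\sum_I g^*(\nabla_{\partial/\partial t}^{\,I}\,v)\,\frac{(g'^*t-g^*t)^I}{I!}.\]
Since $p$ is odd, the terms with $|I|\geq 2$ are divisible by $p^{m+1}$. So the sum is congruent to $g^*v+p^m\nabla_\delta v$. It follows that $P_{g'}\equiv P_g\pmod{p^m}$, and that modulo $p^{m+1}$
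\begin{equation}\label{difference}
[P_{g'}]-[P_g]=\ks_2(\delta).
\end{equation}

If $P_g\equiv P\pmod{p^m}$, then by (\ref{difference}) and the surjectivity of $\ks_2$ there is $g'\equiv g\pmod{p^m}$ with $P_{g'}\equiv P\pmod{p^{m+1}}$. Passing to the limit gives an adapted lifting.

Suppose that $g\neq g'$ are both adapted, and take the largest $m$ with $g\equiv g'\pmod{p^m}$. Then $\delta\neq 0$ and $\ks_2(\delta)=0$, which is impossible. So adapted liftings are unique, and they glue. The resulting morphism is \'etale by \ref{etale}.
\end{proof}

\begin{rmk}\label{functorial}
By the uniqueness in \ref{iso} and \ref{formal}, the construction $f\mapsto\hat f$ respects identities and composition.
\end{rmk}

\subsection{Step IV}
If $X_1$ is proper, then so is $\cX_1$, and $\hat f$ is the completion of a morphism $\tilde f:\cX_1\ra\cX_2$ by \cite[5.4.1]{EGA}. This morphism is proper and \'etale, hence finite, and \ref{criterion} is proved in this case.

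Now assume $n=\dim X_1=\dim X_2\geq 2$. We use the compactifications $\cX_i^*$ of Appendix \ref{appendix}. Choose $r>0$ such that, for $i=1,2$, the $r$-th power of the canonical bundle of $\cX_i/W$ extends to a very ample bundle $L_i$ on $\cX_i^*$. We also need the following standard fact.

\begin{lemma}\label{hartogs}
Let $Y$ be a complex manifold and $A\subset Y$ an analytic subset of codimension at least $2$. Then every holomorphic map $Y-A\ra\Gamma\backslash D$ extends to $Y$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is a ball. Then $Y-A$ is simply connected, so the map lifts to $D$, which we realize as a bounded convex domain. The lift extends to a map into $\overline D$ by the Hartogs theorem. The extension has values in $D$ by the maximum principle.
\end{proof}

\begin{prop}
The morphism $\hat f$ is the completion of an \'etale morphism $\tilde f:\cX_1\ra\cX_2$, and $\tilde f_\C$ is finite.
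\end{prop}

\begin{proof}
Since $\hat f$ is \'etale, $\hat f^*L_2\cong L_1$ on $\hat\cX_1$. Take sections of $L_2$ which embed $\cX_2^*$ in a projective space. By \ref{koecher}, their pullbacks are sections of $L_1$ on $\cX_1^*$. These satisfy the equations of $\cX_2^*$ and have no common zero on $X_1$. So they define an \'etale morphism $\tilde f:\cU\ra\cX_2$ with completion $\hat f$, where $\cU\subset\cX_1$ is an open neighborhood of $X_1$.

Every prime divisor of $\cX_1^*$ meets $X_1$, by \ref{divisors}. So $\cX_1-\cU$ is a subset of codimension at least $2$ of the generic fiber. By \ref{hartogs}, the rational map $\tilde f_\C$ extends holomorphically to a map into $\cX_2(\C)$, and hence it is a morphism. Therefore $\tilde f$ is defined on all of $\cX_1$. Its Jacobian is invertible in codimension $1$, so it is \'etale.

By \cite{KK}, $\tilde f_\C$ extends to a morphism $\bar f:\cX_{1,\C}^*\ra\cX_{2,\C}^*$ of the Baily--Borel compactifications. The bundles $\bar f^*L_2$ and $L_1$ agree outside codimension $2$ on a normal variety, so they agree. Thus $\bar f$ is finite. Then $Y=\bar f^{-1}(\cX_{2,\C})$ is normal, finite over $\cX_{2,\C}$, and \'etale over it in codimension $1$. By purity it is finite \'etale over $\cX_{2,\C}$, and so it is smooth. By \ref{hartogs}, the identity of $\cX_{1,\C}$ extends to a map $Y\ra\cX_{1,\C}$. Hence $Y=\cX_{1,\C}$.
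\end{proof}

This completes the proofs of \ref{criterion} and \ref{main}.

\section{Application: automorphisms and correspondences}\label{application}

\begin{thm}\label{isom}
If $\cX_1$ has rank at least $2$, then reduction modulo $p$ is a bijection
\[\Isom_W(\cX_1,\cX_2)\ra\Isom_k(X_1,X_2).\]
In particular, a Shimura scheme of rank at least $2$ is determined among all Shimura schemes by its special fiber.
\end{thm}

\begin{proof}
Let $f$ be an isomorphism of the special fibers. By \ref{ladic}, both $f$ and $f^{-1}$ satisfy the hypothesis of \ref{criterion}. Their liftings are mutually inverse by \ref{functorial}. This proves surjectivity.

For injectivity, let $u$ be an automorphism of $\cX_1$ which is trivial on $X_1$. It has finite order, because $\Gamma_1$ has finite index in its normalizer in $\Aut(D_1)$. If $u\neq 1$, we may assume that its order is a prime $s$. On an affine open $\Spf R$ of $\hat\cX_1$, write $u^*=1+p^mA$, where $m\geq 1$ and $A$ is a $W$-linear operator on $R$ which is nonzero modulo $p$. Since $p$ is odd, $(u^*)^s\equiv 1+sp^mA\pmod{sp^{m+1}}$. So $u^s\neq 1$, a contradiction.
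\end{proof}

\begin{cor}
Let $g\geq 2$, $N\geq 3$ and $p\nmid 2N$. Let $\mathcal A_{g,N}$ be a connected component of the moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with full level $N$ structure. Then
\[\Aut_k(\mathcal A_{g,N})=\mathrm{Sp}_{2g}(\Z/N)/\{\pm1\}.\]
\end{cor}

\begin{proof}
The group on the right acts faithfully over $W$. By \ref{isom}, it is enough to see that the complex fiber has no other automorphisms. The normalizer of the principal congruence subgroup in $\mathrm{PSp}_{2g}(\R)$ is discrete and contains $\mathrm{PSp}_{2g}(\Z)$. The latter is classically known to be a maximal discrete subgroup, so the two are equal.
\end{proof}

\begin{thm}\label{corr}
Let $\cX_1$ be a proper Shimura scheme of rank at least $2$.
\begin{enumerate}
\item For any Shimura scheme $\cX_2$, every finite \'etale correspondence $X_1\longleftarrow Z\ra X_2$ lifts to a finite \'etale correspondence $\cX_1\longleftarrow\cZ\ra\cX_2$.
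\item Every connected $k$-variety $Y$ which has a finite \'etale cover in common with $X_1$ lifts to a smooth projective $W$-scheme whose complex fiber is a quotient of $D_1$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) We may assume that $Z$ is connected. The cover $Z\ra X_1$ lifts to a finite \'etale cover $\cZ\ra\cX_1$, and $\cZ$ is a proper Shimura scheme of rank at least $2$. Apply \ref{main} to $Z\ra X_2$.

(2) Choose a connected common cover $Z$ which is Galois over $Y$, with group $\Delta$, and lift it to $\cZ$ as in (1). By \ref{isom}, the action of $\Delta$ lifts to $\cZ$. The lifted action is free, because each fixed locus is proper over $W$ and has empty special fiber. Then $\cZ/\Delta$ lifts $Y$.
\end{proof}

\appendix
\section{A formal Koecher principle}\label{appendix}

Let $\cX\ra\cS$ be a Shimura scheme of relative dimension $n\geq 2$. By \cite[\S 5.2]{MP}, $\cS$ has a minimal compactification $\cS^*$ with the following properties. It is normal, flat and projective over $W$, its boundary strata are flat over $W$, its complex fiber is the Baily--Borel compactification, and a power of the Hodge bundle $\omega$ extends to an ample bundle on it. Let $\cX^*$ be the normalization of $\cS^*$ in $\cX$. Since $G^{\ad}$ is $\Q$-simple and $n\geq 2$, the boundary $\cX^*-\cX$ has dimension at most $n-2$ in both fibers. In particular $X$ is dense in the special fiber of $\cX^*$.

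\begin{lemma}
A positive power of the canonical bundle of $\cX/W$ extends to an ample bundle $L$ on $\cX^*$.
\end{lemma}

\begin{proof}
It suffices to show that the canonical bundle and $\omega$ have isomorphic positive powers. Over $\C$, they are the homogeneous line bundles attached to two characters of the centralizer of $\mu$. On the derived group, these characters are obtained, up to positive factors and a common sign, by pairing with $\mu$ under the Killing form and under the trace form of the symplectic representation. On each simple factor over $\overline\Q$, the ratio of these two forms is a positive rational number. The ratios are all equal, because both forms are defined over $\Q$ and the Galois group permutes the factors transitively. This proves the claim over $\C$, and hence, after taking a further power, over $W[1/p]$. It extends over $W$, because $X$ is an irreducible principal divisor in the regular scheme $\cX$.
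\end{proof}

\begin{lemma}\label{divisors}
Every prime divisor of $\cX^*$ meets $X$.
\end{lemma}

\begin{proof}
By properness it meets the special fiber in dimension at least $n-1$. The boundary of the special fiber has dimension at most $n-2$.
\end{proof}

\begin{prop}\label{koecher}
For $j\geq 0$, the map $H^0(\cX^*,L^j)\ra H^0(\hat\cX,L^j)$ is bijective.
\end{prop}

\begin{proof}
Denote the two sides by $A_j\subset\hat A_j$. The ring $\bigoplus_j\hat A_j$ is a domain. Each $\hat A_m$ is torsion free and $p$-adically complete, and $\hat A_m/p$ embeds in $H^0(X,L^m)$. The latter space equals $H^0(X',L^m)$, where $X'$ is the normalization of the reduced special fiber of $\cX^*$, because $X'-X$ has codimension at least $2$.

The special fiber of $\cX^*$ is generically reduced. So $L$ has the same degree $c$ on $X'$ and on the generic fiber. Thus
\[\operatorname{rank}\hat A_m\leq c\,m^n/n!+O(m^{n-1}),\qquad
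\operatorname{rank}A_m= c\,m^n/n!+O(m^{n-1}).\]
Let $0\neq s\in\hat A_j$. For large $m$, these estimates show that the submodules $sA_m$ and $A_{m+j}$ of $\hat A_{m+j}$ intersect nontrivially. So $s=b/a$ with $a\in A_m$ and $b\in A_{m+j}$.

At each closed point of $X$, the section $a$ divides $b$ in the completed local ring, and hence in the local ring. So the polar divisor of $b/a$ does not meet $X$, and it is empty by \ref{divisors}. Since $\cX^*$ is normal, $s\in A_j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe} T. Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{BoT} F. Bogomolov and Yu. Tschinkel, \emph{Unramified correspondences}, arXiv:math/0202223.

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CN} C. Cornut and M.-H. Nicole, \emph{Cristaux et immeubles}, Bull. Soc. Math. France \textbf{144} (2016).

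\bibitem{DA} M. D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. \textbf{26} (2020).

\bibitem{Elk} N. Elkies, \emph{The Klein quartic in number theory}, in The eightfold way, Cambridge Univ. Press, 1999.

\bibitem{Et} J.-Y. \'Etesse, \emph{Descente \'etale des $F$-isocristaux surconvergents et rationalit\'e des fonctions $L$ de sch\'emas ab\'eliens}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Ked} K. Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, in Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem{KK} P. Kiernan and S. Kobayashi, \emph{Satake compactification and extension of holomorphic mappings}, Invent. Math. \textbf{16} (1972).

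\bibitem{Kis1} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{Kis2} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem{Kr1} R. Krishnamoorthy, \emph{Correspondences without a core}, Algebra Number Theory \textbf{12} (2018).

\bibitem{Kr2} R. Krishnamoorthy, \emph{Rank 2 local systems, Barsotti--Tate groups, and Shimura curves}, Algebra Number Theory \textbf{16} (2022).

\bibitem{LO} M. Lieblich and M. Olsson, \emph{Generators and relations for the \'etale fundamental group}, Pure Appl. Math. Q. \textbf{6} (2010).

\bibitem{Lov} T. Lovering, \emph{Filtered $F$-crystals on Shimura varieties of abelian type}, preprint, 2017.

\bibitem{MP} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ecole Norm. Sup. \textbf{52} (2019).

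\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Mo} S. Mochizuki, \emph{A theory of ordinary $p$-adic curves}, Publ. Res. Inst. Math. Sci. \textbf{32} (1996).

\bibitem{Mok} N. Mok, \emph{Metric rigidity theorems on Hermitian locally symmetric manifolds}, World Scientific, 1989.

\bibitem{RZ} M. Rapoport and Th. Zink, \emph{A finiteness theorem in the Bruhat--Tits building: an application of Landvogt's embedding theorem}, Indag. Math. \textbf{10} (1999).

\bibitem{Xia} J. Xia, \emph{On the deformation of a Barsotti--Tate group over a curve}, arXiv preprint, 2013.

\end{thebibliography}

\end{document}
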